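\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ch}{\operatorname{ch}}

\title[Extension theorems in arbitrary codimension]{Extension theorems for varieties of arbitrary codimension over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, for $p\le 2$, the $L^p\to L^r$ extension estimates of a homogeneous variety over a finite field are governed by the dimensions of its linear sections. There is no condition on the degree, the codimension, the singularities or the characteristic. After a finite extension of the ground field, the resulting range is sharp apart from its boundary line. For all $1\le m<d$, we also give an explicit $m$-dimensional variety in $\F_q^d$ with the optimal $L^2\to L^r$ range, apart from the endpoint $r=2d/m$. The proofs rest on a bilinear estimate for pairs of varieties that depends only on their degrees, which we derive from a Hodge--Riemann inequality in positive characteristic. An application to point-hyperplane incidences is included.
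\end{abstract}
\maketitle

\section{Introduction}
Let $\F_q$ be a finite field of any characteristic, $\K$ its algebraic closure, and $\chi$ a nontrivial additive character of $\F_q$. Let $V\subset\K^d$ be the common zero set of some polynomials of degree at most $\Delta$. It may be singular or reducible. We write $m=\dim V$ and $V(\F_q)=V\cap\F_q^d$. We give $\F_q^d$ the counting measure $dc$, and $V(\F_q)$ the uniform probability measure $d\sigma$. The extension of a function $f$ on $V(\F_q)$ is
\[(fd\sigma)^\vee(x)=\frac1{|V(\F_q)|}\sum_{\xi\in V(\F_q)}f(\xi)\chi(x\cdot\xi),\]
and $R_V^*(p\to r)$ is the least constant $C$ for which
\[\|(fd\sigma)^\vee\|_{L^r(\F_q^d,dc)}\le C\|f\|_{L^p(V,d\sigma)}\]
holds for every $f$. The extension problem of Mockenhaupt and Tao \cite{MT} asks when this constant is bounded independently of $q$.

We write $X\ll Y$ if $X\le CY$, where $C$ may depend on $d$, $\Delta$ and the exponents, but not on the field or on $V$. We write $X\sim Y$ if $X\ll Y\ll X$, and $p'$ for the conjugate exponent of $p$.

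Linear sections give necessary conditions. Call a linear subspace of $\K^d$ \emph{rational} if it is defined over $\F_q$. If $H$ is rational and $f=1_{V\cap H}$, then $(fd\sigma)^\vee=\sigma(V\cap H)$ on $H^\perp$. Hence
\begin{equation}\label{lower}
R_V^*(p\to r)\ge q^{(d-\dim H)/r}\,\sigma(V\cap H)^{1/p'}.
\end{equation}
Also, when $|V(\F_q)|\sim q^m$ and $m<d$, boundedness requires
\begin{equation}\label{nec}
r\ge \frac{2d}{m}\quad\text{and}\quad r\ge\frac{dp'}{m};
\end{equation}
see \cite{MT}. A guiding expectation in the subject is that subspaces are the only further obstruction.

Most of the evidence concerns quadrics. Sharp $L^2$ estimates for paraboloids in high even dimensions are due to Iosevich, Koh and Lewko \cite{IKL}. For the anisotropic paraboloid in three dimensions over prime fields, Lewko \cite{Le} recently reached $r>10/3$. Spheres of radius zero were treated in \cite{IKLPS}, and Koh, Lee and Pham proved the following result for cones.

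\begin{theorem}[\cite{KLP}]\label{thm:KLP}
Suppose that $d\equiv0\bmod 4$ and $q\equiv3\bmod4$, and let $V$ be the cone $\xi_d^2=\xi_1^2+\dots+\xi_{d-1}^2$. Then $R_V^*(2\to r)\ll1$ for $r>(2d+4)/d$.
\end{theorem}

Koh and Pham \cite{KP} turned the underlying cone estimate into a point-hyperplane incidence bound, and deduced an $L^p\to L^4$ estimate for spheres. Pham and Xue have since obtained the sharp $L^p\to L^4$ estimate for spheres in odd dimensions \cite{PX2}, and the sharp $L^2\to L^r$ estimate in even dimensions \cite{PX1}. Beyond quadrics, sharp results are known for special families, such as curves \cite{MT} and homogeneous surfaces in $\F_q^3$ \cite{KS}. For a general variety, the available tools are the Stein--Tomas argument \cite{MT} and its refinement by Fraser and Rakhmonov \cite{FR}. These use the size of $(d\sigma)^\vee$, and in general they do not reach \eqref{lower}.

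We prove an upper bound of the same shape as \eqref{lower} for every variety. Let $V_\infty\subset\K^d$ be the \emph{asymptotic cone} of $V$, that is, the affine cone over the points at infinity of the projective closure of $V$. It has dimension $m$, and it equals $V$ when $V$ is homogeneous. For $0\le j\le d$, put
\[k_j=k_j(V)=\max\{\dim(V_\infty\cap H): H\text{ rational},\ \dim H=j\},\]
and define
\[e(p,r)=\max_{0\le j\le d}\Big(\frac{d-j}{r}-\frac{m-k_j}{p'}\Big),\qquad \kappa(V)=\max_{0\le j<d}\frac{d-j}{m-k_j}\in[1,\infty].\]

\begin{theorem}\label{thm:main}
Suppose that $|V(\F_q)|\sim q^m$ and $1<p\le2\le r<\infty$. For every $\epsilon>0$, we have
\[R_V^*(p\to r)\ll q^{e(p,r)+\epsilon}.\]
If the maximum defining $e(p,r)$ is attained by only one $j$, then $\epsilon$ can be omitted. In particular, $R_V^*(p\to r)\ll1$ for $r>\kappa(V)p'$.
\end{theorem}

We call a homogeneous variety $V$ \emph{split} over $\F_q$ if, for every $j$, there is a rational $H$ of dimension $j$ such that $V\cap H$ has an irreducible component of dimension $k_j$ defined over $\F_q$. Every homogeneous variety is split over all extensions of a suitable finite field: choose for each $j$ a section of largest dimension over $\K$, and take a field of definition of these sections and their components.

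\begin{theorem}\label{thm:cone}
Let $V$ be a homogeneous variety that is split over $\F_q$, and let $1<p\le2\le r<\infty$. Then, for every $\epsilon>0$,
\[q^{e(p,r)}\ll R_V^*(p\to r)\ll q^{e(p,r)+\epsilon}.\]
Moreover, $R_V^*(p\to r)\sim q^{e(p,r)}$ for all but finitely many values of $r/p'$. The constant $R_V^*(p\to r)$ is bounded if $r>\kappa(V)p'$, and grows like a power of $q$ if $r<\kappa(V)p'$.
\end{theorem}

Here are three examples.
\begin{enumerate}
\item For a homogeneous hypersurface whose largest rational subspace has dimension $w$, we have $\kappa=(d-w)/(d-1-w)$. Theorem \ref{thm:KLP} is an instance with $w=d/2-1$.
\item Let $q$ be odd and $d\ge4$ be even. Let $V$ be the cone over a smooth intersection of two quadrics, and suppose that one of its maximal subspaces, which have dimension $d/2-1$, is rational. Then $k_j=j$ for $j<d/2$, $k_{d/2}=d/2-1$, and $k_j=j-2$ for $j>d/2$. The critical $L^2$ exponent is $(2d+4)/(d-2)$.
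\item Let $V$ be the cone over the Veronese embedding of $\PP^{m-1}$ of degree $n$. A subcone of dimension $k$ spans at least $\binom{k+n-1}{n}$ dimensions, and this is attained. The critical $L^2$ exponent is $2\binom{m+n-2}{n-1}$.
\end{enumerate}

Since only rational subspaces occur in Theorem \ref{thm:main}, it also shows that the range \eqref{nec} is attained, apart from the line $r=2d/m$, in every dimension and codimension.

\begin{theorem}\label{thm:explicit}
Let $1\le m<d$. Let $P_1,\dots,P_m\in\F_q[t]$ be irreducible polynomials whose degrees are the first $m$ primes that are at least $d$. Let $V$ be the Zariski closure of the image of
\[(t_1,\dots,t_m)\longmapsto\sum_{i=1}^m\frac{(1,t_i,\dots,t_i^{d-1})}{P_i(t_i)}.\]
Then $|V(\F_q)|\sim q^m$, and $R_V^*(p\to r)\ll1$ whenever $r>2d/m$ and $r\ge dp'/m$.
\end{theorem}

For a general homogeneous variety, we do not settle the line $r=\kappa(V)p'$ or the range $p>2$. For inhomogeneous varieties, Theorem \ref{thm:main} need not be sharp, because $V_\infty$ can have larger sections than $V$. For spheres in even dimensions, for example, it gives the range of \cite{PX1}, without the endpoint, only when the Witt index of the form is $d/2-1$.

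\medskip
\paragraph{\textbf{Applications:}}
Let $\mathcal P$ be a set of points and $\Pi$ a set of hyperplanes in $\PP^{d-1}(\F_q)$, and let $I(\mathcal P,\Pi)$ count the incident pairs. The standard spectral bound is
\begin{equation}\label{vinh}
\Big|I(\mathcal P,\Pi)-\frac{|\mathcal P||\Pi|}{q}\Big|\ll q^{\frac{d-2}2}|\mathcal P|^{1/2}|\Pi|^{1/2};
\end{equation}
see \cite{Vi}. Koh and Pham \cite{KP} improved it for points on certain quadrics. Their passage to cones, together with our extension estimate, gives a bound for points on any projective variety.

\begin{theorem}\label{thm:inc}
Let $V\subset\K^d$ be homogeneous of dimension $m\ge2$, and let $\mathcal P$ lie on the projective variety of $V$. If $2\kappa(V)<r<\infty$, then
\[\Big|I(\mathcal P,\Pi)-\frac{|\mathcal P||\Pi|}{q}\Big|\ll q^{\frac{m-1}2-\frac1r}|\mathcal P|^{\frac12}|\Pi|^{1-\frac1r}.\]
For split $V$, this fails when $r<2\kappa(V)$.
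\end{theorem}

This improves \eqref{vinh} when $(q|\Pi|)^{1-2/r}$ is small compared with $q^{d-m}$.

\section{A new bilinear estimate}
For $E,A\subset\F_q^d$, let $\mathcal N(E,A)$ be the operator norm from $\ell^2(A)$ to $\ell^2(E)$ of the matrix $(\chi(x\cdot\xi))_{x\in E,\,\xi\in A}$. Plancherel's theorem gives $\mathcal N(E,A)^2\le q^d$. We seek a better bound when $E$ and $A$ lie on varieties $Z$ and $S$ of the same dimension $s$. Two examples show what can be expected.

\begin{example}\label{ex1}
Let $Z$ be a rational subspace and $E=Z(\F_q)$. By Plancherel's theorem on $Z$, the number $\mathcal N(E,A)^2$ is $q^s$ times the largest number of points of $A$ in a coset of $Z^\perp$. So it can equal $q^s\deg S$.
\end{example}

\begin{example}
If $Z$ and $S$ are orthogonal rational subspaces, then $\mathcal N(Z(\F_q),S(\F_q))^2=q^{2s}$. So some transversality is needed.
\end{example}

The next theorem says that the bound in Example \ref{ex1} survives when $Z$ is curved.

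\begin{theorem}\label{thm:bil}
Let $Z,S\subset\K^d$ be irreducible closed varieties of dimension $s$. Let $E\subset Z(\F_q)$ and $A\subset S(\F_q)$ consist of smooth points. Suppose that $(T_xZ)^\perp\cap S_\infty=\{0\}$ for every $x\in E$. Then
\[\mathcal N(E,A)^2\le q^s\deg Z\,\deg S.\]
\end{theorem}

The varieties need not be defined over $\F_q$, and their degrees may grow with $q$. We will use the theorem with $S\subset V$ and with $Z$ passing through a level set of $(fd\sigma)^\vee$.

\section{Proof of Theorem \ref{thm:bil}}
We will obtain the matrix $(\chi(x\cdot\xi))$ from intersection numbers of cycles on the variety
\[z^q-z=(x^{(q)}-x)\cdot\xi,\qquad (x,\xi)\in Z\times S,\]
where $x^{(q)}=(x_1^q,\dots,x_d^q)$. The theorem then becomes a Cauchy--Schwarz inequality for the intersection form. The model is the proof of the Riemann hypothesis for curves by the Hodge index theorem \cite{Gr}. Similar configurations of cycles occur on Shimada's Frobenius incidence varieties \cite{Sh}.

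In higher dimensions, the positivity we need is the non-strict inequality in Grothendieck's standard conjecture of Hodge type \cite{Kl}. We deduce it from the hard Lefschetz theorem in Proposition \ref{prop:HR}. We neither prove nor need the strict inequality.

In this section, $H^*(Y)$ is the \'etale cohomology of a projective variety $Y$ over $\K$, with coefficients in $\overline\Q_\ell$ for a prime $\ell\nmid q$, and with Tate twists trivialized. We write $R^s(Y)\subset H^{2s}(Y)$ for the space of polynomials of degree $s$, with rational coefficients, in Chern classes of vector bundles. Divisor classes are rational multiples of classes of line bundles. We often omit pullbacks from the notation. A class $u$ is \emph{numerically trivial} if $\int_Yuv=0$ for all $v\in H^*(Y)$. For a polynomial $G$, the polynomial $G[a,b]$ is defined by
\[G(a)-G(b)=(a-b)\,G[a,b].\]

\begin{lemma}\label{lem:HL}
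Let $Y$ be an irreducible projective variety of dimension $N$, and let $L_1,\dots,L_K$ be ample divisor classes. If $u\in H^{N-K}(Y)$ and $L_1\cdots L_Ku=0$, then $u$ is numerically trivial.
\end{lemma}
\begin{proof}
The hard Lefschetz theorem for intersection cohomology \cite[Th\'eor\`eme 5.4.10]{BBD} says that $L_1:IH^{N-1}(Y)\to IH^{N+1}(Y)$ is bijective. The natural map $H^*(Y)\to IH^*(Y)$ is $H^*(Y)$-linear, and is bijective in degree $2N$. This proves the case $K=1$.

For the general case we use the argument of Bloch and Gieseker \cite{BG}. After scaling, the $L_j$ are line bundles. The tautological class $\vartheta$ on $Y'=\PP(\bigoplus L_j)$ is ample, and is a root of $G(t)=\prod(t-L_j)$. The class $u'=uG[\vartheta,0]$ has degree $\dim Y'-1$, and $\vartheta u'=-G(0)u=0$. Since $\int_{Y'}u'v=\int_Yuv$ for $v\in H^*(Y)$, the case $K=1$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:per}
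Let $Y$ be an irreducible projective variety of dimension $2n+1$. Let $L$ be an ample divisor class, and $F$ a nef one with $F^2=0$. Suppose that $u\in H^{2n}(Y)$ is not numerically trivial, and that $Lu=\lambda Fu$ with $\lambda\in\overline\Q_\ell$. Then $\Q(\lambda)$ is not an imaginary quadratic field.
\end{lemma}
\begin{proof}
Suppose that it is, and embed it in $\mathbb C$. Let $\Omega$ be the open sector spanned by $1$ and $\lambda$, and put $\Sigma=\Omega\cap\Q(\lambda)$. Each $z\in\Sigma$ has the form $a\lambda+b$ with $a,b$ positive and rational. The ample class $L(z)=aL+bF$ then satisfies $L(z)u=zFu$.

Given a $K\times K$ matrix $(z_{ij})$ with entries in $\Sigma$, consider the ample classes $L_j=\sum_i\mathrm{pr}_i^*L(z_{ij})$ on $Y^K$. Since $F^2=0$, we have
\[L_1\cdots L_K\,u^{\otimes K}=\operatorname{per}(z_{ij})\,(Fu)^{\otimes K},\]
where $\operatorname{per}$ is the permanent. By Lemma \ref{lem:HL}, this permanent is never zero.

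For large $K$, choose $z,z'\in\Omega$ with $(z'/z)^K=-1$. The matrix with $z$ on the diagonal, $z'$ in the positions $(i,i+1\bmod K)$, and zeros elsewhere has permanent $z^K+z'^K=0$. The permanent is an affine function of the entry $z_{11}$, and at this matrix its slope is $z^{K-1}\ne0$. Move all the other entries slightly so that they lie in $\Sigma$, which is dense in $\overline\Omega$. The value of $z_{11}$ that makes the permanent vanish lies in $\Q(\lambda)$ and is close to $z$. So it lies in $\Sigma$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:HR}
Let $X$ be an irreducible projective variety of dimension $2s\ge2$, and let $h$ be ample. If $\gamma\in R^s(X)$ and $h\gamma=0$, then $(-1)^s\int_X\gamma^2\ge0$.
\end{proposition}
\begin{proof}
Suppose that $(-1)^s\int_X\gamma^2<0$. We will construct an eigenvector that Lemma \ref{lem:per} forbids. We may replace $\gamma$ and $h$ by positive multiples.

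\textbf{Step 1: two vector bundles.} The Adams operations separate the homogeneous parts of the Chern character. So we may assume that $\gamma=\ch(\varkappa)$ for a virtual vector bundle $\varkappa$. For large $k$, any given vector bundle is a quotient of a sum of copies of $\OO(-kh)$. Hence $\pm\varkappa=[E_\pm(-kh)]-r_\pm[\OO(-kh)]$ for some vector bundles $E_\pm$. As $h\gamma=0$, this gives
\[\ch(E_\pm)=r_\pm\pm\gamma.\]
Adding trivial bundles, we arrange that $r_+=r_-=(n+1)/2$ with $n\ge s$. Scaling $h$, we arrange that $E_\pm(h/2)$ are globally generated.

\textbf{Step 2: a class of known sign.} Let $\zeta$ be the hyperplane class of $\PP^n$, and put $\omega=h+\zeta$. The subring of $H^*(X\times\PP^n)$ generated over $\Q$ by $h$ and $\zeta$ is
\[T=\Q[h,\zeta]/(h^{2s+1},\zeta^{n+1}).\]
Up to a positive factor in the integral, this is the cohomology ring of the complex manifold $\PP^{2s}\times\PP^n$. So it satisfies the classical hard Lefschetz theorem and Hodge--Riemann relations.

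Since $\dim T_s=s+1$ and $\dim T_{s+n+1}=s$, there is a nonzero $g\in T_s$ with $\omega^{n+1}g=0$. It is not divisible by $h$, by the hard Lefschetz theorem for $\PP^{2s-1}\times\PP^n$. We normalize it so that $g\equiv\zeta^s\pmod h$. We have
\[(-1)^s\int\omega^ng^2>0,\qquad T_{s+n}=\Q\,\omega^ng\oplus\omega^{n+1}T_{s-1}.\]
As $X$ is irreducible, $\gamma^2$ is a rational multiple of $h^{2s}$. Therefore
\[\gamma^2\omega^{n-s}=\rho\,\omega^ng+\omega^{n+1}\tau\]
for some $\rho\in\Q$ and $\tau\in T_{s-1}$. Multiplying by $g$ gives $\int_X\gamma^2=\rho\int\omega^ng^2$, so $\rho<0$. From $h\gamma=0$ we also get $\gamma\omega^{n-s}g=\omega^n\gamma$ and $\omega^{n+1}\gamma=0$. Thus $u_0=\gamma+\sqrt\rho\,g$ satisfies
\begin{equation}\label{u0}
\omega^{n+1}u_0=0,\qquad \gamma\omega^{n-s}u_0=\sqrt\rho\,\omega^nu_0+\omega^{n+1}\tau.
\end{equation}

\textbf{Step 3: the eigenvector.} Let $F$ be the class of a point of $\PP^1$. On $X\times\PP^n\times\PP^1$, the bundle $\mathcal E=E_+(F)\oplus E_-(-F)$ has Chern character $n+1+2\gamma F$. Its total Chern class is therefore $1+c\gamma F$, where $c=(-1)^s2\cdot s!$. The variety $Y=\PP(\mathcal E)$ has dimension $2s+2n+1$, and its tautological class $\vartheta$ is a root of
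\[G(t)=t^{n+1}+(-1)^{s+1}c\gamma F\,t^{n-s}.\]
Put $\lambda=c\sqrt\rho/(n+1)$ and $t_0=-\omega+\lambda F$. Then
\[(-1)^{n+1}G(t_0)=\omega^{n+1}+cF\big(\gamma\omega^{n-s}-\sqrt\rho\,\omega^n\big),\]
which annihilates $u_0-cF\tau$ by \eqref{u0}. Hence the class
\[u=(u_0-cF\tau)\,G[\vartheta,t_0]\in H^{2s+2n}(Y)\]
satisfies $(\vartheta-t_0)u=0$. The class $L=\vartheta+\omega+2F$ is ample by Step 1, and $Lu=(\lambda+2)Fu$. Finally, $G[\vartheta,t_0]$ is monic of degree $n$ in $\vartheta$, so $\int_YuF\gamma\omega^n=\int_X\gamma^2\ne0$. This contradicts Lemma \ref{lem:per}.
\end{proof}

Theorem \ref{thm:bil} assumes transversality at the points of $E$, but not at the points of $A$. As a result, one of our two families of cycles will be annihilated only by a nef class. The next proposition handles this by blowing up.

\begin{proposition}\label{prop:nef}
Let $X$ be a projective variety of pure dimension $2s\ge2$, and let $\pi:X\to Y$ be a morphism to an irreducible projective variety. Let $H$ be ample on $X$, and $h$ ample on $Y$. Suppose that $\alpha\in R^s(X)$ and $\beta\in R^s(Y)$ satisfy
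\[H\alpha=0,\qquad(\pi^*h)\alpha=0,\qquad h\beta=0.\]
Then $(-1)^s\int_X(\alpha+\pi^*\beta)^2\ge0$.
\end{proposition}
\begin{proof}
By summing over components, we may assume that $X$ is irreducible. There is a finite surjective $Y'\to Y$, with $Y'$ irreducible, on which the bundles that occur in $\beta$ have filtrations with line bundle quotients. To obtain it, cut their joint flag bundle by general hypersurfaces of high degree; each of these lowers the dimension of every fiber by one \cite[Lemma 3.1]{KV}. Replace $Y$ by $Y'$, and $X$ by a component of $X\times_YY'$ that dominates it. Finite pullback preserves ampleness. Since every divisor class is a difference of ample ones, we can now write
\[\beta=\sum_{j=1}^Mc_jD_{j1}\cdots D_{js},\qquad c_j\in\Q,\]
with all $D_{ji}$ ample on $Y$. After rescaling, all $h/M-D_{ji}$ are ample as well.

For rational $\epsilon>0$, put $L=\pi^*h+\epsilon H$ and $D_{j0}=\epsilon H/(2M)$. Then $L/M-D_{ji}$ is ample on $X$ for $0\le i\le s$, and
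\begin{equation}\label{err}
L(\alpha+\pi^*\beta)=2M\sum_jc_jW_j,\qquad W_j=D_{j0}D_{j1}\cdots D_{js}.
\end{equation}

We construct blow-ups $X_M\to\dots\to X_0=X$. On $X_{j-1}$, take general sections of the globally generated line bundles $ND_{j0},\dots,ND_{js}$, with $N$ sufficiently divisible. Their common zero scheme has dimension at most $s-1$. Let $X_j$ be its blow-up, and let $\zeta_j$ be the exceptional divisor divided by $N$. Put $G_j(t)=\prod_{i=0}^s(D_{ji}-t)$. Then
\begin{equation}\label{rel}
G_j(\zeta_j)=0,\qquad \zeta_j\cdot H^k(X_{j-1})=0\quad(k\ge2s).
\end{equation}
The first relation holds because the sections have no common zero once the exceptional divisor is removed from them. The second holds because $\zeta_j$ is supported over the center, which has no cohomology in these degrees.

The variety $X_j$ embeds in $\PP(\bigoplus_i\OO(-ND_{ji}))$ with tautological class $-N\zeta_j$. So $\Theta-\zeta_j$ is ample whenever all $\Theta-D_{ji}$ are ample on $X_{j-1}$. By induction, $jL/M-\zeta_1-\dots-\zeta_j$ is ample on $X_j$ for $j\ge1$. In particular, if $L_j=L-\zeta_1-\dots-\zeta_j$, then $L_M$ is ample.

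Set $e_j=G_j[L_{j-1},\zeta_j]-G_j[L_{j-1},0]\in R^s(X_j)$. By \eqref{rel},
\[L_Me_j=L_je_j=G_j(L_{j-1})-\big(G_j(L_{j-1})-G_j(0)\big)=W_j.\]
With \eqref{err} and \eqref{rel}, this shows that $L_M$ annihilates
\[\gamma=\alpha+\pi^*\beta-2M\sum_jc_je_j.\]
Each $e_j$ is a multiple of $\zeta_j$, so it annihilates $H^{2s}(X_{j-1})$. Proposition \ref{prop:HR} now gives
\begin{equation}\label{almost}
(-1)^s\Big(\int_X(\alpha+\pi^*\beta)^2+4M^2\sum_jc_j^2\int_{X_j}e_j^2\Big)\ge0.
\end{equation}

Regard $e_j^2$ as a polynomial in $\zeta_j$ with zero constant term, and divide it by $G_j$. In the remainder, the coefficient of $\zeta_j^k$ lies in $H^{4s-2k}(X_{j-1})$, and $k\le s$. So the terms with $k\ge1$ vanish by \eqref{rel}. The constant term is $W_j$ times a universal polynomial in $L_{j-1}$ and the $D_{ji}$. Since $W_j$ annihilates every $\zeta_i$, we may replace $L_{j-1}$ by $L$ there. Thus $\int e_j^2$ is a polynomial in $\epsilon$, and it is divisible by $\epsilon$ because of the factor $D_{j0}$. Let $\epsilon\to0$ in \eqref{almost}.
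\end{proof}

We next describe the cycles. If $\Lambda\subset X$ is regularly embedded of codimension $s$, then $\OO_\Lambda$ has a finite resolution by vector bundles, and we put $[\Lambda]=\ch_s(\OO_\Lambda)\in R^s(X)$. Multiplication by this class is intersection with $\Lambda$ in the usual sense, also after pullback \cite[\S18.1]{Fu}.

\begin{lemma}\label{lem:model}
Let $U$ be a smooth irreducible variety of dimension $s\ge1$. Let $u_1,\dots,u_s$ be functions on $U$ that are local coordinates at their only common zero $o$. Let $P$ be an irreducible projective variety of dimension $s$, with a nonzero section $y_0$ of $\OO_P(1)$. Let $y_1,\dots,y_s$ be sections of $\OO_P(1)$ on $U\times P$, and suppose that $y_0,\dots,y_s$ have no common zero on $o\times P$. Let $\mathcal M\subset U\times P\times\PP^1$ be the closure of
\[z^q-z=\sum_{i=1}^su_iy_i/y_0,\]
and suppose that $\mathcal M$ is open in a projective variety $X$ of pure dimension $2s$. Then the varieties $\Lambda_c=o\times P\times c$, for $c\in\F_q$, are regularly embedded in $X$, and
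\[\int_X[\Lambda_c]^2=(-1)^s\deg P.\]
Moreover, $L\,([\Lambda_c]-[\Lambda_{c'}])=0$ for every line bundle $L$ on $X$ whose restriction to $\mathcal M$ is the pullback of some $\OO(a,b)$ from $P\times\PP^1$.
\end{lemma}
\begin{proof}
Consider the hypersurface
\begin{equation}\label{hyp}
z_0^q\sum_{i=1}^su_iy_i=(z^q-zz_0^{q-1})\,y_0.
\end{equation}
It contains no fiber of the projection to $P$, so it is flat over $P$. Where $y_0\ne0$, it is \'etale over $U\times P$. Hence it is reduced and equals $\mathcal M$.

In the ambient space, $\Lambda_c$ is locally cut out by the regular sequence $u_1,\dots,u_s,z^q-z$. Equation \eqref{hyp} is a combination of these functions whose coefficients have no common zero on $\Lambda_c$. So $\Lambda_c$ is regularly embedded in $\mathcal M$, and its normal bundle is the kernel of a surjection $\OO_P^{s+1}\to\OO_P(1)$. The top Chern class of this kernel has degree $(-1)^s\deg P$.

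The same argument, with the sequence $u_1,\dots,u_s,y_0$, shows that the scheme $\Gamma=o\times\{y_0=0\}\times\PP^1$ is regularly embedded in $\mathcal M$. We work in the Grothendieck group of coherent sheaves of finite Tor-dimension supported over $o$. There
\[\OO_{\Lambda_c}-\OO_{\Lambda_c}(-1,0)=\OO_{\Gamma\cap\{z=c\}}=\OO_\Gamma-\OO_\Gamma(0,-1),\]
which does not depend on $c$. Also, $\OO(0,1)$ is trivial on $\Lambda_c$. So $\varkappa=\OO_{\Lambda_c}-\OO_{\Lambda_{c'}}$ satisfies $\varkappa\otimes L=\varkappa$. On $X$ this gives $(e^L-1)\ch(\varkappa)=0$, and therefore $L\ch(\varkappa)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bil}]
We may assume that $s\ge1$ and that $E$ and $A$ are nonempty. Let $\overline Z$ and $\overline S$ be the projective closures, with homogeneous coordinates $[\xi_0:\xi]$ on $\overline S$. Put
\[X^a=\{(x,\xi,z)\in Z\times S\times\mathbb A^1: z^q-z=(x^{(q)}-x)\cdot\xi\}.\]

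\textbf{Step 1: the points of $E$.} Near $x_0\in E$, take local coordinates $u_i$ on $Z$, and write $x^{(q)}-x=\sum u_i\,a_i(x)$. The vectors $a_i(x_0)$ form a basis of $T_{x_0}Z$. By hypothesis, the sections $y_0=\xi_0$ and $y_i=a_i(x)\cdot\xi$ have no common zero on $x_0\times\overline S$. Let $Z^\circ$ be a small open neighborhood of $E$, and let $X^\circ$ be the part over $Z^\circ$ of the closure of $X^a$ in $Z\times\overline S\times\PP^1$. Near each point of $E$, it is the variety $\mathcal M$ of Lemma \ref{lem:model}, with $P=\overline S$.

\textbf{Step 2: the points of $A$.} Choose functions $\eta_1,\dots,\eta_s$ that vanish on $A$ and are local coordinates at each of its points. After dividing them by a function that is a unit on $A$, we can write
\[\xi^{(q)}-\xi=\sum_{i=1}^s\eta_i(\xi)\,b_i(\xi)\]
on a smooth open set $S^\circ\supset A$, where the $b_i$ are polynomial maps. Choose $N\ge1$ at least as large as their degrees.

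Compactify the bundles $\OO(N)^s$ and $\OO(N)$ over $\overline S$ to a $\PP^s$-bundle and a $\PP^1$-bundle. Both are trivial over $S$. In their fiber product, let $Y$ be the closure of
\[\Big\{(\xi,y,v)\in S^\circ\times\mathbb A^s\times\mathbb A^1: v^q-v=\sum\eta_i(\xi)y_i\Big\}.\]
It is irreducible, because its dense open part where $\eta\ne0$ is an affine bundle over an open subset of $S\times\mathbb A^1$. Near each point of $A$, it is the variety of Lemma \ref{lem:model}, with $P=\PP^s$. Let $h$ be the sum of the two divisors at infinity and of $\OO_{\overline S}(N')$, with $N'$ so large that $h$ is ample.

\textbf{Step 3: the map.} Define $\pi:X^a\to Y$ by
\[y_i=x^{(q)}\cdot b_i(\xi),\qquad v=x\cdot\xi-z.\]
It lands in $Y$ because $v^q-v=x^{(q)}\cdot(\xi^{(q)}-\xi)$ on $X^a$. By \eqref{hyp}, the section $\xi_0z/z_0$ is regular on $X^\circ$. So $\pi$ extends to $X^\circ$, and maps it into the total space of $\OO(N)^{s+1}$. In particular, $\pi^*h=\OO(N',0)$ on $X^\circ$.

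Let $X$ be the closure of the graph of $\pi$ in $\overline Z\times\overline S\times\PP^1\times Y$. It contains $X^\circ$ as an open set. Let $H$ be the ample class $\OO(1,1,1)+\pi^*h$. For generic $\xi$, the map $x\mapsto y$ is given by $s$ polynomials of degree at most $q$. The maps $X^a\to Z\times S$ and $(\xi,y,v)\mapsto(\xi,y)$ both have degree $q$. So B\'ezout's theorem gives
\[\pi_*[X]=b\,[Y],\qquad 0\le b\le q^s\deg Z.\]

\textbf{Step 4: intersection numbers.} Lemma \ref{lem:model} gives disjoint subvarieties $\Lambda_{x,c}\subset X$ and disjoint subvarieties $\Lambda'_{\xi,c'}\subset Y$, for $x\in E$, $\xi\in A$ and $c,c'\in\F_q$. On $\Lambda_{x,c}\cong\overline S$, the inverse image of $\Lambda'_{\xi,c'}$ is the reduced smooth point $\xi$ if $c+c'=x\cdot\xi$, and is empty otherwise. So $\int_X[\Lambda_{x,c}]\,\pi^*[\Lambda'_{\xi,c'}]$ is $1$ or $0$ accordingly.

Take rational numbers with $\sum_c\alpha_{x,c}=0$ for each $x$ and $\sum_{c'}\beta_{\xi,c'}=0$ for each $\xi$. By Lemma \ref{lem:model}, the classes $\alpha=\sum\alpha_{x,c}[\Lambda_{x,c}]$ and $\beta=\sum\beta_{\xi,c'}[\Lambda'_{\xi,c'}]$ satisfy the hypotheses of Proposition \ref{prop:nef}. Hence
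\[\deg S\sum\alpha_{x,c}^2+b\sum\beta_{\xi,c'}^2+2(-1)^s\sum_{c+c'=x\cdot\xi}\alpha_{x,c}\beta_{\xi,c'}\ge0.\]
Since $\alpha$ can be scaled by any rational number, it follows that
\[\Big|\sum_{c+c'=x\cdot\xi}\alpha_{x,c}\beta_{\xi,c'}\Big|^2\le b\deg S\,\sum|\alpha_{x,c}|^2\sum|\beta_{\xi,c'}|^2.\]
This bounds the norm of a real matrix, so it also holds for complex vectors with zero sums. Take $\alpha_{x,c}=g(x)\chi(c)$ and $\beta_{\xi,c'}=f(\xi)\chi(c')$, and divide by $q^2$. We get
\[\Big|\sum_{x,\xi}g(x)f(\xi)\chi(x\cdot\xi)\Big|^2\le q^s\deg Z\,\deg S\,\|g\|_2^2\|f\|_2^2.\qedhere\]
\end{proof}

\section{Equations for finite sets}
To apply Theorem \ref{thm:bil}, we need equations of low degree for a given finite set, and their differentials must be independent. The use of such equations in Kakeya-type problems goes back to Dvir \cite{Dv}. The first two lemmas below are in the spirit of Chardin--Philippon \cite{CP} and Walsh \cite{Wa}. In this section, all constants depend only on $d$.

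For $Y\subset\K^d$ and real $D\ge0$, let $I_D(Y)$ be the space of polynomials of degree at most $D$ that vanish on $Y$. Let $h_Y(D)$ be its codimension among all polynomials of degree at most $D$.

\begin{lemma}\label{lem:growth}
If every component of the variety $Y$ has dimension at least $y$, then $h_Y(D)\gg(D/D')^y\,h_Y(D')$ for $1/2\le D'\le D$.
\end{lemma}
\begin{proof}
Order the components of $Y$. On each one, choose a smooth point and affine linear local coordinates $\ell_1,\ell_2,\dots$ there. Give a nonzero polynomial function $P$ on $Y$ the leading term $(i,\nu)$, where $i$ is the first component on which $P\ne0$, and $\nu$ is the lexicographically least exponent in its expansion there. The polynomials of degree at most $D$ have exactly $h_Y(D)$ leading terms.

For a positive integer $t$ and $0\le e_1,\dots,e_y<t$, the polynomial $P^t\ell_1^{e_1}\cdots\ell_y^{e_y}$ has leading term $(i,t\nu+e)$. Hence $h_Y(t(D'+d))\ge t^yh_Y(D')$. The lemma follows, since $h_Y$ is nondecreasing.
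\end{proof}

Let $q^*$ be the least power of two with $q^*\ge q$. A \emph{profile} is a sequence $\mathbf D=(D_1,\dots,D_d)$ with $1\le D_1\le\dots\le D_d\le q^*$. We put $D_0=1$ and $D_{d+1}=q^*$. A profile is \emph{dyadic} if its entries are powers of two.

\begin{lemma}\label{lem:partition}
Every nonempty $E\subset\F_q^d$ has a partition into sets $E_{\mathbf D}$, indexed by dyadic profiles with $D_1\cdots D_d\ll|E|$, with the following property. There are $F_j\in I_{D_j}(E_{\mathbf D})$, $1\le j\le d$, for which every point of $E_{\mathbf D}$ is an isolated common zero.
\end{lemma}
\begin{proof}
For $x\in E'\subset E$, let $\delta_j(E',x)$ be the least $D\in\{1,2,4,\dots\}$ such that the zero set of $I_D(E')$ has dimension at most $d-j$ at $x$. It is nondecreasing in $j$ and in $E'$. The polynomials $X_i^q-X_i$ show that it is at most $q^*$.

Partition $E_{d+1}=E$ according to the value $D_d=\delta_d(E_{d+1},x)$. Partition each part $E_d$ according to $D_{d-1}=\delta_{d-1}(E_d,x)$, and continue in this way. Each final part $E_{\mathbf D}=E_1$ comes with a chain $E_1\subset\dots\subset E_{d+1}$ and a dyadic profile. Choose $F_j\in I_{D_j}(E_1)$ general, one after another. Each lowers the local dimension of the common zero set by one at every point of $E_1$.

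Let $Y_j$ be the union of the components of dimension at least $d-j+1$ of the zero set of $I_{D_j/2}(E_{j+1})$. Then $E_j\subset Y_j$, also when $D_j=1$. Lemma \ref{lem:growth} gives
\[h_{E_{j+1}}(D_j/2)\ge h_{Y_j}(D_j/2)\gg(D_j/D_{j-1})^{d-j+1}h_{E_j}(D_{j-1}/2).\]
Multiplying these inequalities, we get $|E|\ge h_E(D_d/2)\gg D_1\cdots D_d$.
\end{proof}

The next lemma makes the equations transverse. Its use of the Frobenius map follows Fedder \cite{Fe}.

\begin{lemma}\label{lem:deflate}
Let $\mathbf D$ be a profile, $E\subset\F_q^d$, and $F_j\in I_{D_j}(E)$ for $1\le j\le d$. Suppose that $\dim_\K\OO_x/(F_1,\dots,F_d)\le\mu$ for all $x\in E$, where $\mu\ge2$ is an integer. Then there are $E'\subset E$ with $|E'|\ge\mu^{-C}|E|$, and polynomials $F_j'\in I_{\mu^CD_j}(E')$ whose differentials are independent at every point of $E'$.
\end{lemma}
\begin{proof}
We modify the polynomials in order. Suppose that $F_1,\dots,F_{j-1}$ already have independent differentials on $E$. For $x\in E$, let $\mm$ be its maximal ideal, let $\mathfrak b=(F_1,\dots,F_{j-1})$, and let $Y$ be the smooth germ defined by $\mathfrak b$. Complete $F_1,\dots,F_{j-1}$ to a system of formal coordinates at $x$.

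The order of $F_j$ on $Y$ is at most $\mu$. Indeed, $\mm^\mu\subset(F_1,\dots,F_d)$ in $\OO_x$. If the order were larger, Nakayama's lemma would give $d-1$ generators for this ideal of finite colength.

Let $p_0$ be the characteristic. For a power $Q$ of $p_0$, write $\mathfrak a^{[Q]}$ for the ideal generated by the $Q$-th powers of the elements of $\mathfrak a$. Let $Q\ge1$ be the largest such power with $F_j\in\mm^{[Q]}+\mathfrak b$. Then $Q\le\mu$. Keeping a proportion at least $1/\mu$ of $E$, we may assume that $Q$ does not depend on $x$. Write
\[G=(F_1\cdots F_{j-1})^{Q-1}F_j=\sum_{e\in\{0,\dots,Q-1\}^d}G_e^Q\,X^e.\]
The monomials $X^e$ form a basis of $\K[X]$ over its subring of $Q$-th powers. So $G\in\mathfrak a^{[Q]}$ if and only if all $G_e$ lie in $\mathfrak a$. Since $G\in\mm^{[Q]}$, all $G_e$ vanish at $x$.

Let $\mathfrak a$ be $\mm^{[p_0]}$ or $\mm^{\mu+1}$. If all $G_e$ were in $\mathfrak a+\mathfrak b$, then the coefficient of $(F_1\cdots F_{j-1})^{Q-1}$ in the formal expansion of $G$ would give $F_j\in\mathfrak a^{[Q]}+\mathfrak b$. This is false for both choices of $\mathfrak a$. So a general linear combination $P$ of the $G_e$ has the following properties at every $x\in E$. It vanishes at $x$, its order on $Y$ is at most $\mu$, and its expansion on $Y$ contains a monomial with all exponents below $p_0$.

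Let $b$ be the least degree of such a monomial. Considering the cases $p_0>\mu$ and $p_0\le\mu$ separately, we see that $1\le b\le d\mu$. Keeping a proportion at least $1/(d\mu)$ of $E$, we may assume that $b$ does not depend on $x$.

The $j\times j$ Jacobian minors of $(F_1,\dots,F_{j-1},\,\cdot\,)$ are derivations that generate the vector fields on $Y$. So every composition of fewer than $b$ of them, applied to $P$, vanishes at $x$, while some composition of $b$ of them does not. Let $P'$ be a general linear combination of the compositions of length $b-1$, applied to $P$. Then $P'$ has order exactly one on $Y$ at every $x\in E$, and
\[\deg P'\le D_j+d\mu\sum_{i<j}\deg F_i.\]
Replace $F_j$ by $F_j+\lambda P'$, for general $\lambda\in\K$. Now $F_1,\dots,F_j$ have independent differentials. By semicontinuity, the local colengths are still at most $\mu$. The lemma follows after $d$ such steps.
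\end{proof}

\section{Extension theorems in arbitrary codimension}
We now prove Theorems \ref{thm:main}, \ref{thm:cone} and \ref{thm:explicit}. We use counting measure on both sides, and put
\[Tf(x)=\sum_{\xi\in V(\F_q)}f(\xi)\chi(x\cdot\xi).\]
Thus $R_V^*(p\to r)=|V(\F_q)|^{-1/p'}\|T\|_{\ell^p\to\ell^r}$.

We have $k_0=0$ and $k_d=m$. A hyperplane through the origin lowers the dimension of a cone by at most one, so $k_j-k_{j-1}\in\{0,1\}$. Let $J=\{j:k_j=k_{j-1}\}$. For a profile $\mathbf D$, define
\begin{equation}\label{Phi}
\Phi_V(\mathbf D)=\prod_{j=0}^d\Big(\frac{D_{j+1}}{D_j}\Big)^{k_j+d-j}=(q^*)^m\prod_{j\in J}D_j.
\end{equation}

\begin{lemma}\label{lem:local}
Let $\mathbf D$ be a profile and $E\subset\F_q^d$. Suppose that, for all $x\in E$ and all $j$, the space $\{dF(x):F\in I_{D_j}(E)\}$ has dimension at least $j$. Then
\[\sum_{x\in E}|Tf(x)|^2\ll\Phi_V(\mathbf D)\|f\|_2^2.\]
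\end{lemma}
\begin{proof}
Taking components and singular loci repeatedly, we cover $V$ by the smooth loci of $O(1)$ irreducible subvarieties $S$ of degree $O(1)$. We have $k_j(S)\le k_j(V)$, so $\Phi_S\le\Phi_V$ by the first expression in \eqref{Phi}. It is therefore enough to treat one such $S$, with $f$ supported on its smooth points. Let $s=\dim S$, and let $k_j$ and $J=\{j_1<\dots<j_{d-s}\}$ now refer to $S$. Note that $j_i-k_{j_i}=i$.

Fix $x\in E$. The spaces $I_D(E)$ are defined over $\F_q$. So there is a flag of rational subspaces $H_j\subset\{dF(x):F\in I_{D_j}(E)\}$ with $\dim H_j=j$. We choose in turn vectors $v_i\in H_{j_i}$, over $\K$, outside the set
\[\operatorname{span}(v_1,\dots,v_{i-1})+(S_\infty\cap H_{j_i}).\]
This is possible because the set has dimension at most $i-1+k_{j_i}<j_i$. The $v_i$ are independent, and their span meets $S_\infty$ only at the origin.

These two conditions are open. So general polynomials $G_i\in I_{D_{j_i}}(E)$ have differentials that satisfy them at all $x\in E$ at once. Each point of $E$ is then a smooth point of exactly one component $Z$ of $\{G_1=\dots=G_{d-s}=0\}$. This component has dimension $s$, and $(T_xZ)^\perp\cap S_\infty=\{0\}$. The degrees of these components add up to at most $\prod_{j\in J}D_j$. Apply Theorem \ref{thm:bil} to each of them, and add the results.
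\end{proof}

\begin{proposition}\label{prop:weak}
Let $2<r<\infty$, and put $\nu_j=k_j+2(d-j)/r$ and $\nu=\max_j\nu_j$. Suppose that the maximum is attained by at most two indices. Then, for every nonempty $E\subset\F_q^d$,
\[\min_{x\in E}|Tf(x)|^2\ll q^\nu|E|^{-2/r}\|f\|_2^2.\]
\end{proposition}
\begin{proof}
Put $\theta=1-2/r$, and take the partition of Lemma \ref{lem:partition}. For a profile that occurs in it, set
\[w(\mathbf D)=\Phi_V(\mathbf D)\,q^{-\nu}|E|^{-\theta}.\]
Write $D_{j+1}/D_j=2^{a_j}$, so that $\sum a_j=\log_2q^*$. For a suitable constant $C$, the integer
\[a=\lceil\log_2(C|E|)\rceil-\sum_j(d-j)a_j\]
is nonnegative, because the sum equals $\log_2(D_1\cdots D_d)$. By \eqref{Phi},
\[w(\mathbf D)\sim2^{-\theta a-\sum_j(\nu-\nu_j)a_j}.\]
The number $a$ and the numbers $a_j$ with $\nu_j<\nu$ determine $\mathbf D$, since the two linear relations above determine the remaining one or two $a_j$. Hence $\sum_{\mathbf D}w(\mathbf D)^\eta\ll_\eta1$ for every $\eta>0$. So some profile satisfies $|E_{\mathbf D}|\gg_\eta w^\eta|E|$, where $w=w(\mathbf D)\ll1$.

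By B\'ezout's theorem \cite[Chapter 12]{Fu}, the multiplicities of the isolated common zeros of $F_1,\dots,F_d$ add up to at most $D_1\cdots D_d\ll|E|$. Hence there is an integer $\mu\ge2$, with $\mu\sim_\eta w^{-\eta}$, such that at least $|E|/\mu$ points of $E_{\mathbf D}$ have multiplicity at most $\mu$. Apply Lemma \ref{lem:deflate} to these points. The resulting set $E'$ satisfies the hypothesis of Lemma \ref{lem:local} for the profile with entries $\min(\mu^CD_j,q^*)$. For the entries equal to $q^*$, this follows from the polynomials $X_i^q-X_i$. Therefore
\[\min_E|Tf|^2\le\frac1{|E'|}\sum_{x\in E'}|Tf(x)|^2\ll\mu^{C'}w\,q^\nu|E|^{\theta-1}\|f\|_2^2,\]
where $C'$ depends only on $d$. Taking $\eta=1/C'$ makes $\mu^{C'}w\ll1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $p=2<r$. Then $e(2,r)=(\nu-m)/2$, and the two maxima are attained at the same indices.

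If a single index $j$ attains the maximum, it also does so for some exponents $r_1<r<r_2$ with $r_1>2$. By Proposition \ref{prop:weak}, the $t$-th largest value of $|Tf|$ is
\[\ll q^{k_j/2}\min_{i=1,2}\,(q^{d-j}/t)^{1/r_i}\,\|f\|_2.\]
Summing the $r$-th powers over $t$ gives $\|Tf\|_r\ll q^{\nu/2}\|f\|_2$, as required.

The $\nu_j$ are distinct affine functions of $1/r$, so there is a tie for only finitely many $r$. For these we use a slightly smaller exponent and the monotonicity of $\ell^r$ norms. This costs a factor $q^\epsilon$.

Now let $p\le2$. If $r\le p'$, then the Hausdorff--Young and H\"older inequalities give $\|Tf\|_r\le q^{d/r}\|f\|_p$, which is the term $j=0$ in $e(p,r)$. If $r>p'$, put $\tilde r=2r/p'>2$. Interpolation with $R_V^*(1\to\infty)\le1$ gives
\[R_V^*(p\to r)\le R_V^*(2\to\tilde r)^{2/p'}.\]
Each term in $e(p,r)$ is $2/p'$ times the corresponding term in $e(2,\tilde r)$, so the first two assertions follow. Finally, if $r>\kappa(V)p'$, then the term $j=d$ is zero and all the others are negative.
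\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Since $V$ is split, the Lang--Weil estimate \cite{LW} gives, for each $j$, a rational $H$ of dimension $j$ with $|(V\cap H)(\F_q)|\sim q^{k_j}$. For bounded $q$, the origin supplies the lower bound. In particular, $|V(\F_q)|\sim q^m$. Now \eqref{lower} gives $R_V^*(p\to r)\gg q^{e(p,r)}$, and $e(p,r)>0$ when $r<\kappa(V)p'$. The other assertions follow from Theorem \ref{thm:main}, since there is a tie for only finitely many values of $r/p'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Put $v(t)=(1,t,\dots,t^{d-1})$, and let $\alpha_i$ be any root of $P_i$. The degrees of the $P_i$ are pairwise coprime and at least $d$. So the monomials $\alpha_1^{e_1}\cdots\alpha_m^{e_m}$ with $0\le e_i<d$ are linearly independent over $\F_q$. If $B$ is an $m\times d$ matrix of rank $m$ over $\F_q$, with columns $B_0,\dots,B_{d-1}$, then
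\[\det\big(Bv(\alpha_1),\dots,Bv(\alpha_m)\big)=\sum_e\det(B_{e_1},\dots,B_{e_m})\,\alpha_1^{e_1}\cdots\alpha_m^{e_m}\ne0.\]
Hence $W_\alpha=\operatorname{span}(v(\alpha_1),\dots,v(\alpha_m))$ has dimension $m$, and meets every rational subspace of dimension $d-m$ only at the origin.

The map in the statement is a morphism $\phi$ on the affine variety $\prod_i(\PP^1\setminus\{P_i=0\})$. Consider a formal arc that leaves this variety. Along it, the $i$-th summand of $\phi$ is either regular or has a pole with leading coefficient proportional to some $v(\alpha_i)$, and at least one summand has a pole. These vectors are independent. So $\phi$ has a pole, and its leading coefficient lies in some $W_\alpha$. Thus $\phi$ is proper, hence finite, and $V_\infty\subset\bigcup_\alpha W_\alpha$.

The degrees of the equations of $V$ and the sizes of the fibers of $\phi$ are bounded in terms of $d$. So $|V(\F_q)|\sim q^m$. Also $k_j\le\max(0,j-d+m)$, which gives $\kappa(V)=d/m$. Theorem \ref{thm:main} yields $R_V^*(2\to r)\ll1$ for $r>2d/m$, and H\"older's inequality covers $p\ge2$.

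At $r=2d/m$, we have $\nu_0=\nu_d=m$, and $\nu_j<m$ for all other $j$. By Proposition \ref{prop:weak}, the map $f\mapsto(fd\sigma)^\vee$ is of weak type $(2,2d/m)$ with a bounded constant. Marcinkiewicz interpolation with the $L^1\to L^\infty$ bound gives the strong estimate for $1<p<2$ and $r=dp'/m$. Larger $r$ follow by monotonicity.
\end{proof}

\section{Point-hyperplane incidences (Theorem \ref{thm:inc})}
We pass to cones as in \cite{KP}. Let $\mathcal P'$ and $\Pi'$ be the sets of nonzero vectors of $\F_q^d$ that represent the points and the hyperplanes. Then $\mathcal P'\subset V(\F_q)$. For nonzero $x$ and $\xi$, we have
\[\sum_{a,b\in\F_q^*}\chi(ab\,x\cdot\xi)=(q-1)\big(q\,1_{x\cdot\xi=0}-1\big).\]
It follows that
\[I(\mathcal P,\Pi)-\frac{|\mathcal P||\Pi|}{q}=\frac1{q(q-1)}\sum_{x\in\Pi'}T1_{\mathcal P'}(x).\]
For $r>2\kappa(V)$, the proof of Theorem \ref{thm:main} gives $\|Tf\|_r\ll q^{m/2}\|f\|_2$, with no assumption on $|V(\F_q)|$. By H\"older's inequality, the right side is
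\[\ll q^{\frac m2-2}(q|\mathcal P|)^{\frac12}(q|\Pi|)^{1-\frac1r},\]
which is the stated bound.

Suppose now that $V$ is split and $q$ is large. Then $k_1=1$, so the maximum defining $\kappa(V)$ is attained at some $j\ge1$. Take a rational $H$ of dimension $j$ with $|(V\cap H)(\F_q)|\sim q^{k_j}$. Let $\mathcal P$ consist of the projective points of $V\cap H$, and let $\Pi$ consist of the hyperplanes that contain $H$. Then $|\mathcal P|\sim q^{k_j-1}$, $|\Pi|\sim q^{d-j-1}$, and $I(\mathcal P,\Pi)=|\mathcal P||\Pi|$. The bound of the theorem forces $(d-j)/r\le(m-k_j)/2$, that is, $r\ge2\kappa(V)$. \qed

\end{document}
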